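\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{question}{Question}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\mcc}{\mathcal{C}}
\newcommand{\mch}{\mathcal{H}}
\newcommand{\mcl}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[ ]{Spectral radii of Cayley graphs and lamplighter groups with partially commuting lamps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We show that for each $d\geq3$, every number in the interval $[2\sqrt{d-1}/d,\,1]$ is the spectral radius of a $d$-regular Cayley graph. By Kesten's bounds, no other number is. The result is obtained by passing from a group to a finite quotient through a long chain of lamplighter-type groups, in which the lamps are made to commute one orbit of pairs at a time.

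The method applies to every finitely generated group that virtually embeds in a right-angled Coxeter group. It follows that the normal subgroups of the free group of rank $k$ attain every growth rate in $(\sqrt{2k-1},\,2k-1]$, and that the bottom of the spectrum of the normal covers of a closed hyperbolic surface takes every value in $[0,1/4]$.
\end{abstract}

\section{Introduction}\label{intro}

The spectral radius of a random walk is one of the oldest numerical invariants of a finitely generated group, and goes back to Kesten \cite{Kes1,Kes2}. Let $\mu$ be a symmetric probability measure on a group $G$ whose support is finite and generates $G$. The spectral radius $\rho(G,\mu)$ is the norm of the Markov operator of $\mu$ in $\ell^2(G)$. If $\mu$ is uniform on a symmetric set of $d$ non-trivial elements, then $\rho=\rho(G,\mu)$ is called the spectral radius of the corresponding $d$-regular Cayley graph. In this case Kesten's results give
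\begin{equation}\label{kesten}
\frac{2\sqrt{d-1}}{d}\leq\rho\leq1.
\end{equation}
The lower bound is attained by the tree, and the upper bound is attained exactly when $G$ is amenable.

We study the inverse problem: which numbers in this interval occur? By Grigorchuk's cogrowth formula \cite{Gri}, it is closely tied to the problem of finding the possible growth rates of normal subgroups of a free group. We refer to \cite{GH,KP} for background on these invariants.

Some information is available near the endpoints. Generic groups with long relators come arbitrarily close to the lower bound \cite{Oll}, and there are non-amenable groups with spectral radius arbitrarily close to $1$ \cite{ABL}. Related results on the extreme growth rates of normal subgroups of free and Kleinian groups appear in \cite{BMT,JM}. The closest earlier work that we know is that of Kassabov and Pak \cite{KP}, who proved that the spectral radius takes continuum many values. Bodart \cite{Bod} found a finitely presented group for which it is transcendental. If normality is dropped, so that Cayley graphs are replaced by Schreier graphs, then the growth rates of subgroups of a free group are dense \cite{LWY} and in fact fill an interval \cite{CLWY}. To our knowledge, it was not known whether the spectral radii of Cayley graphs contain an interval, or whether they are dense in \eqref{kesten} for any $d\geq3$.

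Our argument resembles a mechanism used by Grigorchuk and Simanek \cite{GS} for the lamplighter group $\bbZ/2\bbZ\wr\bbZ$ (see also \cite{GZ,LNW}). There, independent Bernoulli variables indexed by the lamps cut the underlying line into blocks, and the spectrum is analyzed one block at a time. We use a decomposition into blocks to compare two different groups. The Bernoulli variables will cut very few edges of a Cayley graph, and yet one chosen relation will be invisible inside every block. Imposing this relation then has almost no effect on the spectral radius. By imposing a great many such relations in succession, we prove the following.

\begin{theorem}\label{t1}
For every $d\geq3$, the set of spectral radii of infinite $d$-regular Cayley graphs is the interval $[2\sqrt{d-1}/d,\,1]$. In particular, every number in $(0,1]$ is the spectral radius of a Cayley graph.
\end{theorem}

Theorem \ref{t1} is a special case of a result on the quotients of a fixed group. Let $\mcc$ be the class of groups having a subgroup of finite index that embeds in a finitely generated right-angled Coxeter group. This class contains the free groups of finite rank, the finitely generated right-angled Artin groups \cite{DJ}, and the fundamental groups of closed hyperbolic surfaces and $3$-manifolds \cite{Agol,HW}. We use the same letter for a measure on a group and for its image in a quotient.

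\begin{theorem}\label{t2}
Let $G\in\mcc$ be finitely generated and let $\mu$ be as above. For every $r\in[\rho(G,\mu),1]$ there is a normal subgroup $N$ of $G$ such that
\[
\rho(G/N,\mu)=r.
\]
Moreover, the map $G\to G/N$ can be made injective on any prescribed finite set.
\end{theorem}

The growth rate of a subgroup $N$ of the free group $F_k$ is $\limsup_n a_n^{1/n}$, where $a_n$ is the number of reduced words of length $n$ in $N$. For a non-trivial normal subgroup it lies in $(\sqrt{2k-1},\,2k-1]$ (see \cite{Gri,JM}).

\begin{corollary}\label{cogrowth}
For $k\geq2$, every number in $(\sqrt{2k-1},\,2k-1]$ is the growth rate of a normal subgroup of $F_k$.
\end{corollary}

The same chains of quotients settle the corresponding problem in Riemannian geometry. We write $\lambda_0$ for the bottom of the spectrum of the Laplacian.

\begin{theorem}\label{t4}
Let $Y$ be a closed connected Riemannian manifold with $\pi_1(Y)\in\mcc$, and let $\tilde{Y}$ be its universal cover. Every number in $[0,\lambda_0(\tilde{Y})]$ is the bottom of the spectrum of a normal cover of $Y$.

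In particular, if $Y$ is hyperbolic of dimension $n\in\{2,3\}$, then every number in $(\frac{n-1}{2},\,n-1]$ is the critical exponent of a normal subgroup of $\pi_1(Y)$.
\end{theorem}

Several ingredients of the proofs come from elsewhere. The finite lamplighter groups that we use are the mod $2$ homology covers whose wall structure was exploited by Arzhantseva, Guentner, and \v{S}pakula \cite{AGS}. Wreath products with partially commuting lamps are the graph-wreath products studied in \cite{KM}. Our embedding into such a product is modeled on the one that Haglund and Wise \cite{HW} build from the hyperplanes of a cube complex. The positive definiteness of the connection probabilities of an invariant percolation is well known (see \cite{LS}).

Section \ref{small} gives a criterion for a quotient map to have a small effect on the spectral radius, and Section \ref{lamps} constructs chains of such maps. Theorems \ref{t1} and \ref{t2} are proved in Section \ref{comp}, and Theorem \ref{t4} in Section \ref{manifolds}. We close with some open problems.

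\section{Preliminaries}\label{prelim}

In this section we collect the standard facts about random walks and Coxeter groups that will be needed.

\subsection{Spectral Radii of Quotients}

Fix $G$ and $\mu$. For a normal subgroup $N$, write $\rho(N)=\rho(G/N,\mu)$, and let $M$ be the Markov operator in $\ell^2(G/N)$. Then (see \cite{Kes1})
\begin{equation}\label{rho}
\rho(N)=\sup_{n\geq1}\mu^{*2n}(N)^{1/2n}=\sup\{\langle Mf,f\rangle:\ f\geq0,\ \|f\|=1\},
\end{equation}
and the first supremum is also a limit. We will use the following consequences.
\begin{itemize}
\item[(R1)] If $G/N$ is finite, then $\rho(N)=1$.
\item[(R2)] If $N\subset N'$, then $\rho(N)\leq\rho(N')$, with equality when $[N':N]<\infty$.
\item[(R3)] If $N_1\subset N_2\subset\cdots$, then $\rho\left(\bigcup_jN_j\right)=\sup_j\rho(N_j)$.
\end{itemize}
The equality in (R2) holds because $\mu^{*2n}(gN)\leq\mu^{*2n}(N)$ for all $g$. Property (R3) follows by interchanging two suprema in \eqref{rho}.

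\subsection{Right-Angled Coxeter Groups}

Let $\Gamma$ be a finite simple graph with vertex set $V$, and write $u\sim v$ for adjacency. The right-angled Coxeter group of $\Gamma$ is
\[
W_\Gamma=\langle\, v\in V\ \mid\ v^2=1,\ \ uv=vu\ \text{ if }u\sim v\,\rangle.
\]
The following facts can be found in \cite{Davis}.
\begin{itemize}
\item[(C1)] For $T\subset V$, the subgroup generated by $T$ is the right-angled Coxeter group of the subgraph induced on $T$. Sending the other generators to $1$ defines a retraction onto this subgroup.
\item[(C2)] If a word $v_1\cdots v_n$ is not a shortest word for the element it represents, then there are $i<j$ such that $v_i=v_j$ and $v_l\sim v_i$ for all $i<l<j$.
\item[(C3)] $W_\Gamma$ is residually finite.
\end{itemize}
A direct product of two right-angled Coxeter groups is again one. Hence $\mcc$ is closed under subgroups, finite direct products, and passage to a group containing a member of $\mcc$ with finite index. By (C3), all groups in $\mcc$ are residually finite.

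\section{Small homomorphisms and chains}\label{small}

Let $S$ be a finite subset of a group $H$ and let $0<\eps<1$. We call a homomorphism $H\to H'$ with kernel $K$ \emph{$(S,\eps)$-small} if there is a real-valued positive definite function $\varphi$ on $H$ such that
\begin{equation}\label{smalldef}
\varphi(1)=1,\qquad \varphi\geq1-\eps\ \text{ on }S,\qquad \varphi=0\ \text{ on }K\setminus\{1\}.
\end{equation}
An injective homomorphism is small for all $S$ and $\eps$, as we see by taking $\varphi\equiv1$. A small homomorphism remains small when it is restricted to a subgroup containing $S$. The definition is motivated by the next lemma.

\begin{lemma}\label{compare}
Let $\mu$ be a symmetric probability measure on $H$ with finite generating support $S$. If $H\to H/K$ is $(S,\eps)$-small, then
\[
\rho(H,\mu)\geq(1-\eps)\,\rho(H/K,\mu).
\]
\end{lemma}

\begin{proof}
Write $\varphi(h)=\langle\sigma(h)\xi,\xi\rangle$ for a unitary representation $\sigma$ and a unit vector $\xi$. Let $\tau$ be the representation of $H$ in $\ell^2(H/K)$, and set
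\[
T=\sum_{s\in S}\mu(s)\,\sigma(s)\otimes\tau(s).
\]
Since $K$ is normal, for every $x\in H/K$ and $h\in H$ we have
\[
\langle(\sigma(h)\otimes\tau(h))(\xi\otimes\delta_x),\,\xi\otimes\delta_x\rangle=\varphi(h)\mathbf{1}_K(h).
\]
By \eqref{smalldef}, this equals $1$ if $h=1$ and $0$ otherwise. Thus the spectral measure of the self-adjoint operator $T$ at $\xi\otimes\delta_x$ has moments $\mu^{*n}(1)$, and so it is supported in $[-\rho(H,\mu),\rho(H,\mu)]$.

It follows that the spectral projection of $T$ for the interval $(\rho(H,\mu),\infty)$ annihilates $\xi\otimes f$ for every $f\in\ell^2(H/K)$. If $f\geq0$ and $\|f\|=1$, we obtain
\[
\rho(H,\mu)\geq\langle T(\xi\otimes f),\xi\otimes f\rangle=\sum_s\mu(s)\varphi(s)\langle\tau(s)f,f\rangle\geq(1-\eps)\sum_s\mu(s)\langle\tau(s)f,f\rangle.
\]
The conclusion now follows from \eqref{rho}.
\end{proof}

An \emph{$(S,\eps)$-chain} for a group $G$ is a finite sequence of homomorphisms
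\[
G=G_0\to G_1\to\cdots\to G_m,
\]
not necessarily surjective, with the following properties: every $G_i$ lies in $\mcc$, the group $G_m$ is finite, and $G_i\to G_{i+1}$ is $(S_i,\eps)$-small, where $S_i$ is the image of $S$ in $G_i$. We say that $G$ \emph{collapses slowly} if it has an $(S,\eps)$-chain for every finite $S\subset G$ and every $\eps\in(0,1)$.

\begin{lemma}\label{closure}
$\,$
\begin{itemize}
\item[(i)] A subgroup of a slowly collapsing group collapses slowly.
\item[(ii)] A group with a slowly collapsing subgroup of finite index collapses slowly.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), place the inclusion map in front of a chain for the larger group.

For (ii), part (i) lets us assume that the subgroup $G_0$ of finite index is normal in the given group $G$. Let $D=G/G_0$. By the Kaloujnine--Krasner theorem, $G$ embeds in $G_0\wr D=G_0^D\rtimes D$, so it suffices to treat this wreath product.

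Given a finite set $S\subset G_0\wr D$, let $S_0\subset G_0$ be the set of all coordinates of elements of $S$. Choose an $(S_0,\eps/|D|)$-chain $G_0\to\cdots\to G_m$, and consider
\[
G_0\wr D\to G_1\wr D\to\cdots\to G_m\wr D.
\]
These groups lie in $\mcc$ and the last one is finite. Let $K$ be the kernel of $G_i\to G_{i+1}$, and let $\varphi=\langle\sigma(\cdot)\xi,\xi\rangle$ be a function for this map as in \eqref{smalldef}. The group $G_i\wr D$ acts on the $|D|$-fold tensor power of the space of $\sigma$, with $D$ permuting the factors. The coefficient of the vector $\xi^{\otimes D}$ is the positive definite function
\[
\big((g_x)_{x\in D},\,y\big)\longmapsto\prod_{x\in D}\varphi(g_x).
\]
It vanishes on $K^D\setminus\{1\}$, and on the image of $S$ it is at least $(1-\eps/|D|)^{|D|}\geq1-\eps$.
\end{proof}

\section{Lamplighter groups with partially commuting lamps}\label{lamps}

This section is devoted to the following result, which is the core of the paper.

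\begin{proposition}\label{collapse}
Every group in $\mcc$ collapses slowly.
\end{proposition}

By Lemma \ref{closure}, it is enough to consider $W=W_\Gamma$. Throughout the section we fix a non-empty set $I\subset V$ of pairwise non-adjacent vertices, and we put $J=V\setminus I$. The subgroup $P$ generated by $I$ is a free product of groups of order $2$, so its Cayley graph is a tree. For $T\subset I$, we denote by $P_T$ the subgroup generated by $T$ and by $\theta_T:P\to P_T$ the retraction. The word length of $p\in P$ is denoted by $|p|$. We also fix an integer $L\geq1$ and a number $t\in(0,1)$, to be specified at the end.

\subsection{A Finite Lamplighter Group}

We first construct the graph that will carry our lamps.

\begin{lemma}\label{finite}
There is a homomorphism $\pi$ from $P$ onto a finite group $Q$ with the following properties, where $X$ is the Cayley graph of $Q$ with respect to $\pi(I)$.
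\begin{itemize}
\item[(i)] $\pi$ is injective on $\{p:|p|\leq L+3\}$.
\item[(ii)] If $|p|\leq L+3$, $T\subset I$, and $\pi(p)\in\pi(P_T)$, then $p\in P_T$.
\item[(iii)] There is a $Q$-invariant bond percolation on $X$ in which each edge is closed with probability $t$, and any two vertices at distance greater than $L$ are connected with probability at most $(1-t)^L$.
\end{itemize}
\end{lemma}

\begin{proof}
By (C3), there is a homomorphism $\pi_0$ from $P$ to a finite group that satisfies (i). Let $\pi_1=(\pi_0\circ\theta_T)_{T\subset I}$ and $Q_1=\pi_1(P)$. The coordinate $T=I$ shows that $\pi_1$ satisfies (i). If $|p|\leq L+3$ and $\pi_1(p)=\pi_1(p')$ with $p'\in P_T$, then
\[
\pi_0(p)=\pi_0(p')=\pi_0(\theta_Tp')=\pi_0(\theta_Tp).
\]
Since $|\theta_Tp|\leq|p|$, this gives $p=\theta_Tp\in P_T$. So $\pi_1$ also satisfies (ii).

The Cayley graph $X_1$ of $Q_1$ is simple and has girth greater than $L$. Let $E_1$ be its edge set, and form the lamplighter group
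\[
(\bbZ/2\bbZ)^{E_1}\rtimes Q_1.
\]
For $a\in I$, let $\pi(a)$ be the element that switches the lamp on the edge $\{1,\pi_1(a)\}$ and moves the lamplighter across this edge. It is an involution, so $\pi$ extends to $P$. Set $Q=\pi(P)$. Since $\pi_1$ factors through $\pi$, properties (i) and (ii) hold for $\pi$.

Let $(c,q)\in Q$, and regard the lamp configuration $c$ as a subgraph of $X_1$. Its vertices of odd degree are $1$ and $q$ if $q\neq1$, and there are none if $q=1$. If $c$ has at most $L$ edges, then it is a forest, so it is a (possibly empty) path from $1$ to $q$. The word read along this path represents $(c,q)$, which is therefore within distance $L$ of the identity. By translation, two vertices of $X$ at distance greater than $L$ have lamp configurations that differ in more than $L$ places.

Now mark the elements of $E_1$ independently with probability $t$, and close an edge of $X$ if the lamp that it switches is marked. This percolation is $Q$-invariant. The marked lamps are constant on each open cluster, and (iii) follows.
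\end{proof}

\subsection{The Groups $H_j$}

We now put a new lamp on every edge of $X$, together with lamps that record the generators in $J$. For $u\in J$, let $P_u=P_{\{a\in I:\,a\sim u\}}$ and $Q_u=\pi(P_u)$. Let $\Omega_I$ be the edge set of $X$, and let
\[
\Omega_J=\{(u,U):\ u\in J,\ U\in Q/Q_u\}.
\]
The \emph{type} of an edge $\{q,q\pi(a)\}$ is $a$, and the type of $(u,U)$ is $u$. Define a graph $\Gamma_0$ on $\Omega_I\sqcup\Omega_J$ by the rules
\begin{align*}
\{q,q\pi(a)\}\sim(u,U)\quad&\Longleftrightarrow\quad a\sim u\ \text{ and }\ q\in U,\\
(u,U)\sim(u',U')\quad&\Longleftrightarrow\quad u\sim u'\ \text{ and }\ U\cap U'\neq\emptyset,
\end{align*}
with no edges inside $\Omega_I$. The first rule does not depend on the choice of the endpoint $q$, since $\pi(a)\in Q_u$ when $a\sim u$. The group $Q$ acts on $\Gamma_0$ by left translation.

Call a pair of distinct edges of $X$ \emph{near} if an endpoint of one is within distance $L$ of an endpoint of the other, and \emph{far} otherwise. Let $\Gamma_1$ be obtained from $\Gamma_0$ by joining all near pairs. Then add the $Q$-orbits of far pairs one at a time, in any order. This produces $Q$-invariant graphs
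\[
\Gamma_1\subset\Gamma_2\subset\cdots\subset\Gamma_m,
\]
and $\Omega_I$ is a clique in $\Gamma_m$.

Write $y_\omega$ for the generator of $W_{\Gamma_j}$ that corresponds to the vertex $\omega$. For $1\leq j\leq m$, define $\iota_j:W\to W_{\Gamma_j}\rtimes Q$ by
\[
\iota_j(a)=y_{\{1,\pi(a)\}}\,\pi(a)\quad(a\in I),\qquad\qquad\iota_j(u)=y_{(u,Q_u)}\quad(u\in J).
\]
These elements are involutions, because $\pi(a)$ fixes the edge $\{1,\pi(a)\}$. If $a\sim u$, then both factors of $\iota_j(a)$ commute with $\iota_j(u)$. If $u\sim u'$, then $\iota_j(u)$ and $\iota_j(u')$ commute. Hence $\iota_j$ is a homomorphism. The groups $H_j=\iota_j(W)$ lie in $\mcc$, and we have natural surjections
\begin{equation}\label{hchain}
W\to H_1\to H_2\to\cdots\to H_m.
\end{equation}

Given a word $v_1\cdots v_n$ in the alphabet $V$, let $p_l\in P$ be the product of those letters among $v_1,\ldots,v_l$ that belong to $I$. Then
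\begin{equation}\label{word}
\iota_j(v_1\cdots v_n)=y_{\omega_1}\cdots y_{\omega_n}\,\pi(p_n),\qquad
\omega_l=\begin{cases}
\{\pi(p_{l-1}),\pi(p_l)\} & \text{if } v_l\in I,\\
(v_l,\pi(p_l)Q_{v_l}) & \text{if } v_l\in J.
\end{cases}
\end{equation}
Note that $\omega_l$ has type $v_l$.

Our first observation is that making the near pairs commute costs nothing.

\begin{lemma}\label{near}
The homomorphism $\iota_1$ is injective.
\end{lemma}

\begin{proof}
Suppose $v_1\cdots v_n$ is a shortest word for a non-trivial element of the kernel. Then $y_{\omega_1}\cdots y_{\omega_n}=1$ in $W_{\Gamma_1}$. By (C2), there are $i<k$ such that $\omega_i=\omega_k$ and $\omega_l\sim\omega_i$ in $\Gamma_1$ for all $i<l<k$. In particular, $v_i=v_k$. We will show that $v_i$ commutes with $v_{i+1}\cdots v_{k-1}$. The word can then be shortened, which is a contradiction.

If $v_i\in J$, then every neighbor of $\omega_i$ in $\Gamma_1$ has a type adjacent to $v_i$, and the claim is clear.

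Now suppose $v_i=a\in I$. Put $x=\pi(p_i)$, so that $\omega_i=\{x,x\pi(a)\}$, and put $z_l=p_i^{-1}p_l$ for $i\leq l<k$. The sequence $(z_l)$ starts at $1$, and at each step it either stays put or crosses an edge of the Cayley tree of $P$. Every $\omega_l\in\Omega_I$ with $i<l<k$ forms a near pair with $\omega_i$. Hence $x\pi(z_l)$ is always within distance $L+2$ of $x$ in $X$. It follows by induction that
\[
|z_l|\leq L+2,\qquad\qquad i\leq l<k.
\]
Indeed, if $|z_{l-1}|\leq L+2$, then $|z_l|\leq L+3$, while $\pi(z_l)=\pi(z)$ for some $z$ with $|z|\leq L+2$. Lemma \ref{finite}(i) gives $z_l=z$.

Since $\omega_k=\omega_i$, we have $\pi(z_{k-1})\in\{1,\pi(a)\}$, and so $z_{k-1}\in\{1,a\}$. The sequence $(z_l)$ never crosses the edge $\{1,a\}$ of the tree, because $\omega_l\neq\omega_i$ for $i<l<k$. Therefore $z_{k-1}=1$.

Finally, let $i<l<k$ and $v_l=u\in J$. The relation $\omega_l\sim\omega_i$ says that $u\sim a$ and $\pi(z_l)\in Q_u$. By Lemma \ref{finite}(ii) we have $z_l\in P_u$, so $z_l$ commutes with $u$. Consequently
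\[
v_{i+1}\cdots v_{k-1}=\Bigg(\prod_{\substack{i<l<k\\ v_l\in J}}z_lv_lz_l^{-1}\Bigg)z_{k-1}=\prod_{\substack{i<l<k\\ v_l\in J}}v_l,
\]
and each factor on the right commutes with $a$.
\end{proof}

Next we show that each orbit of far pairs costs very little. This is where the decomposition into blocks is used. Set
\[
\eta=t+4(1-t)^L.
\]

\begin{lemma}\label{far}
Let $S\subset W$ consist of elements of word length at most $\ell$, where $\ell\geq1$ and $\ell\eta<1$. For $1\leq j<m$, the map $H_j\to H_{j+1}$ is $(\iota_j(S),\ell\eta)$-small.
\end{lemma}

\begin{proof}
Let $\mathcal{O}$ be the orbit of far pairs that is added to $\Gamma_j$ to obtain $\Gamma_{j+1}$. The stabilizer in $Q$ of an edge of $X$ has order $2$, so each edge belongs to at most four pairs in $\mathcal{O}$.

Start with the percolation from Lemma \ref{finite}(iii). Whenever the two edges of a pair in $\mathcal{O}$ are open and lie in the same cluster, close both of them. We do this for all such pairs simultaneously. The result is a $Q$-invariant percolation on $X$ with two properties:
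\begin{itemize}
\item each edge is closed with probability at most $\eta$;
\item the set of open edges of a cluster never contains a pair from $\mathcal{O}$.
\end{itemize}

We lift it to the Cayley graph of $H_j$. Let $\bar{h}\in Q$ be the image of $h\in H_j$. Declare the step from $h$ to $h\iota_j(v)$ to be open if $v\in J$, or if $v\in I$ and the edge $\{\bar{h},\bar{h}\pi(v)\}$ of $X$ is open. Write $h\leftrightarrow h'$ if $h$ and $h'$ are joined by open steps. This is a random equivalence relation on $H_j$ whose law is invariant under left translation. Define
\[
\varphi(h)=\bbP(1\leftrightarrow h).
\]
The indicator function of an equivalence relation is a positive definite kernel, and $\varphi(h^{-1}h')=\bbP(h\leftrightarrow h')$. Hence $\varphi$ is positive definite. Clearly $\varphi(1)=1$, and a union bound gives $\varphi\geq1-\ell\eta$ on $\iota_j(S)$.

Suppose that $h$ lies in the kernel of $H_j\to H_{j+1}$, and that $1\leftrightarrow h$ in some configuration. Then $\bar{h}=1$. By \eqref{word}, $h$ is a product of generators $y_\omega$ with $\omega\in\Omega_J\cup E$, where $E$ is the set of open edges in the cluster of $1$ in $X$. The graphs $\Gamma_j$ and $\Gamma_{j+1}$ induce the same subgraph on $\Omega_J\cup E$. By (C1), the map $W_{\Gamma_j}\to W_{\Gamma_{j+1}}$ is injective on the subgroup generated by these $y_\omega$, so $h=1$. Thus $\varphi$ vanishes at all non-trivial elements of the kernel.
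\end{proof}

\subsection{Reduction of the Chromatic Number}

It remains to see that the last group in \eqref{hchain} is simpler than $W$. We measure this by the chromatic number $\chi$ of the defining graph.

\begin{lemma}\label{last}
The group $W_{\Gamma_m}$ embeds in $W_\Lambda\rtimes A$, where $A$ is a finite group and $\Lambda$ is a finite graph whose chromatic number is at most that of the subgraph of $\Gamma$ induced on $J$.
\end{lemma}

\begin{proof}
The subgroup $A$ generated by the lamps in $\Omega_I$ is finite, because $\Omega_I$ is a clique in $\Gamma_m$. For $\omega\in\Omega_J$, let $A_\omega\subset A$ be generated by the neighbors of $\omega$ in $\Omega_I$. The vertices of $\Lambda$ are the pairs $(\omega,xA_\omega)$ with $\omega\in\Omega_J$ and $x\in A$. Two of them are adjacent if their first coordinates are adjacent in $\Gamma_m$ and their cosets intersect. The group $A$ acts on $\Lambda$ by translation.

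Inspection of the defining relations shows that there are homomorphisms
\begin{align*}
W_{\Gamma_m}&\to W_\Lambda\rtimes A, & y_\omega&\mapsto(\omega,A_\omega),\\
W_\Lambda\rtimes A&\to W_{\Gamma_m}, & (\omega,xA_\omega)&\mapsto xy_\omega x^{-1},
\end{align*}
both equal to the identity on $A$. The second is a left inverse of the first, so the first is injective. The map sending $(\omega,xA_\omega)$ to the type of $\omega$ takes adjacent vertices of $\Lambda$ to adjacent vertices of $J$. This gives the bound on $\chi(\Lambda)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{collapse}:]
We show by induction on $\chi(\Gamma)$ that $W=W_\Gamma$ collapses slowly. If $\chi(\Gamma)=0$, then $W$ is trivial. Otherwise, let $I$ be a color class in a proper coloring with $\chi(\Gamma)$ colors.

Let a finite set $S\subset W$ and $\eps\in(0,1)$ be given, and let $\ell\geq1$ bound the word lengths of the elements of $S$. Choose $t$ and then $L$ so that $\ell\eta\leq\eps$. By Lemmas \ref{near} and \ref{far}, every map in \eqref{hchain} is small with parameter $\eps$ for the image of $S$.

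The graph $\Lambda$ of Lemma \ref{last} satisfies $\chi(\Lambda)<\chi(\Gamma)$, so $W_\Lambda$ collapses slowly. By Lemma \ref{closure}, so do the groups $W_\Lambda\rtimes A$, $W_{\Gamma_m}$, $W_{\Gamma_m}\rtimes Q$, and $H_m$, in this order. Appending an $(\iota_m(S),\eps)$-chain for $H_m$ to \eqref{hchain} gives an $(S,\eps)$-chain for $W$.
\end{proof}

\subsection*{Example.} Suppose $\Gamma$ has no edges, which is the case relevant to Theorem \ref{t1}. We may then take $I=V$, so that the only lamps are those on the edges of $X$. The chain \eqref{hchain} starts at a free product and ends at a subgroup of the finite lamplighter group $(\bbZ/2\bbZ)^{\Omega_I}\rtimes Q$. Together with Lemma \ref{compare}, this already shows that the spectral radii are dense in \eqref{kesten}. To reach a prescribed value exactly, we must repeat the construction starting from one of the intermediate groups $H_j$. This is the reason for working with the whole class $\mcc$.

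\section{Computation of the Set of Spectral Radii}\label{comp}

We now combine Proposition \ref{collapse} with Lemma \ref{compare} to approach a given value from below.

\begin{proof}[Proof of Theorem \ref{t2}:]
If $r=1$, we may take $N=G$ for the first assertion. Assume $r<1$. We construct normal subgroups $\{1\}=N_1\subset N_2\subset\cdots$ such that
\begin{equation}\label{induct}
G/N_n\in\mcc\qquad\text{and}\qquad\left(1-\frac1n\right)r\leq\rho(N_n)\leq r.
\end{equation}
The conditions hold for $n=1$. Given $N_n$, let $S$ be the support of $\mu$ in $G/N_n$ and let $\eps=1/(n+1)$. By Proposition \ref{collapse}, there is an $(S,\eps)$-chain
\[
G/N_n=G_0\to G_1\to\cdots\to G_m.
\]
After replacing each $G_i$ by the image of $G$ in it, we may assume that all the maps are surjective.

We have $\rho(G_0,\mu)\leq r$, while $\rho(G_m,\mu)=1>r$ by (R1). Let $i$ be the largest index for which $\rho(G_i,\mu)\leq r$. Then $i<m$, and Lemma \ref{compare} gives
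\[
\rho(G_i,\mu)\geq(1-\eps)\rho(G_{i+1},\mu)\geq(1-\eps)r.
\]
So the kernel $N_{n+1}$ of $G\to G_i$ satisfies \eqref{induct}. By (R3), the subgroup $N=\bigcup_nN_n$ has $\rho(N)=r$.

For the last assertion, let $B\subset G$ be finite. Since $G$ is residually finite, there is a normal subgroup $N'$ of finite index such that $G\to G/N'$ is injective on $B$. Then $G\to G/(N\cap N')$ is also injective on $B$, and $\rho(N\cap N')=\rho(N)$ by (R2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}:]
By \eqref{kesten}, we need only realize each value $r$ in the interval. Let $G$ be the free product of $d$ groups of order $2$, and let $\mu$ be uniform on the $d$ generators. The Cayley graph is the $d$-regular tree, so $\rho(G,\mu)=2\sqrt{d-1}/d$.

If $r<1$, apply Theorem \ref{t2} and choose the quotient so that the generators remain distinct and non-trivial. Its Cayley graph is $d$-regular with spectral radius $r$, and it is infinite by (R1). For $r=1$, use the amenable group $D_\infty\times(\bbZ/2\bbZ)^{d-2}$ with its $d$ standard involutions. The last assertion holds because $2\sqrt{d-1}/d\to0$ as $d\to\infty$.
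\end{proof}

\begin{proof}[Proof of Corollary \ref{cogrowth}:]
Let $\mu$ be uniform on the free generators of $F_k$ and their inverses. If a normal subgroup $N$ has growth rate $\alpha$, then Grigorchuk's formula \cite{Gri} states that
\[
\rho(N)=\begin{cases}
\dfrac{1}{2k}\left(\alpha+\dfrac{2k-1}{\alpha}\right) & \text{if }\alpha>\sqrt{2k-1},\\[3mm]
\dfrac{\sqrt{2k-1}}{k} & \text{otherwise.}
\end{cases}
\]
The first expression is an increasing bijection from $(\sqrt{2k-1},\,2k-1]$ onto $(\sqrt{2k-1}/k,\,1]$. By Theorem \ref{t2}, every number in the latter interval equals $\rho(N)$ for some $N$.
\end{proof}

\noindent\textit{Remark.} Every normal subgroup of $F_k$ is an increasing union of normal closures of finite sets. Hence Theorem \ref{t2} and (R3) show that the spectral radii of finitely presented groups on $k$ generators are dense in $[\sqrt{2k-1}/k,\,1]$.

\section{The Relation with the Spectral Theory of Covering Manifolds}\label{manifolds}

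Let $Y$ be a closed connected Riemannian manifold and let $G=\pi_1(Y)$ act on $\tilde{Y}$ by deck transformations. For a normal subgroup $N$, put $Y_N=N\backslash\tilde{Y}$ and
\[
\lambda(N)=\lambda_0(Y_N)=\inf\left\{\frac{\int|\nabla f|^2}{\int f^2}:\ 0\neq f\in C_c^\infty(Y_N)\right\}.
\]
Then $\lambda(N)=0$ when $G/N$ is finite. It is standard that $\lambda(N')\leq\lambda(N)$ when $N\subset N'$, as one sees by taking the $\ell^2$ norm of a test function along the fibers.

If $N$ is the union of normal subgroups $N_1\subset N_2\subset\cdots$, then
\begin{equation}\label{union}
\lambda(N)=\inf_n\lambda(N_n).
\end{equation}
Indeed, let $O\subset\tilde{Y}$ be open and relatively compact. Only finitely many $g\in N$ satisfy $gO\cap O\neq\emptyset$, and they all lie in $N_n$ for large $n$. For such $n$, the image of $O$ in $Y_{N_n}$ maps injectively to $Y_N$. Thus every test function on $Y_N$ can be transplanted to some $Y_{N_n}$.

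The following is the analog of Lemma \ref{compare}.

\begin{lemma}\label{comparemfd}
There are a finite set $S\subset G$ and a constant $C$ with the following property. If $N\subset N'$ are normal subgroups, $\eps<1/2$, and $G/N\to G/N'$ is $(S,\eps)$-small, then
\[
\sqrt{\lambda(N)}\leq\frac{\sqrt{\lambda(N')}+C\sqrt{\eps}}{1-\sqrt{2\eps}}.
\]
\end{lemma}

\begin{proof}
Choose a smooth function $\psi\geq0$ on $\tilde{Y}$ with compact support $Z$ such that $\sum_g\psi(g^{-1}x)=1$ for all $x$. Let $S=\{g:gZ\cap Z\neq\emptyset\}$.

Let $\varphi=\langle\sigma(\cdot)\xi,\xi\rangle$ be as in \eqref{smalldef}, where $\sigma$ is a representation of $G/N$ in a Hilbert space $\mch$ with cyclic vector $\xi$. Define
\[
w(x)=\sum_{g\in G}\psi(g^{-1}x)\,\sigma(g)\xi.
\]
Then $w(gx)=\sigma(g)w(x)$, so $w$ is a smooth map from $Y_N$ to $\mch$. If $x\in hZ$, then
\[
w(x)-\sigma(h)\xi=\sum_{g\in hS}\psi(g^{-1}x)\big(\sigma(g)\xi-\sigma(h)\xi\big),
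\]
and the gradient of $w$ at $x$ is obtained by differentiating the coefficients of this sum. For $g\in hS$ we have $\|\sigma(g)\xi-\sigma(h)\xi\|^2=2-2\varphi(h^{-1}g)\leq2\eps$. Hence
\begin{equation}\label{wbound}
1-\sqrt{2\eps}\leq\|w\|\leq1,\qquad\qquad\|\nabla w\|\leq C\sqrt{\eps},
\end{equation}
where $C$ depends only on $\psi$.

Let $K=N'/N$. Since $K$ is normal in $G/N$, \eqref{smalldef} shows that the $K$-orbit of each vector $\sigma(g)\xi$ is orthonormal. Thus $\mch$ is spanned by countably many copies of the regular representation of $K$. A weighted direct sum of the orthogonal projections onto these copies is an injective intertwining operator. Its polar part embeds $\mch$ isometrically and $K$-equivariantly in $\ell^2(K;\mcl)$ for some Hilbert space $\mcl$. In these coordinates,
\[
w(x)=\big(w_1(k^{-1}x)\big)_{k\in K}
\]
for a smooth map $w_1:Y_N\to\mcl$.

Given $0\neq f\in C_c^\infty(Y_{N'})$, pull it back to $Y_N$. Summing over the $K$-translates of a fundamental domain gives
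\[
\int_{Y_N}\|fw_1\|^2=\int_{Y_{N'}}\|fw\|^2,\qquad\qquad\int_{Y_N}\|\nabla(fw_1)\|^2=\int_{Y_{N'}}\|\nabla(fw)\|^2.
\]
Each scalar component of $fw_1$ lies in the Sobolev space $H^1(Y_N)$, in which $C_c^\infty(Y_N)$ is dense because $Y_N$ is complete. So $\lambda(N)$ is at most the ratio of the second integral to the first. By \eqref{wbound},
\[
\|\nabla(fw)\|\leq|\nabla f|+C\sqrt{\eps}\,|f|,\qquad\qquad\|fw\|\geq(1-\sqrt{2\eps})|f|.
\]
Taking the infimum over $f$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}:]
The value $0$ is attained by $Y$ itself, so fix $0<\beta\leq\lambda_0(\tilde{Y})$. Let $N_1=\{1\}$, and suppose we have found $N_n$ with $G/N_n\in\mcc$ and $\lambda(N_n)\geq\beta$. Take an $(S,\eps)$-chain of surjections for $G/N_n$, with $S$ as in Lemma \ref{comparemfd} and $\eps=1/(n+2)$. Along this chain, $\lambda$ decreases from $\lambda(N_n)$ to $0$. Let $G/N_{n+1}$ be the last term for which $\lambda\geq\beta$. The next term has $\lambda<\beta$, so Lemma \ref{comparemfd} gives
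\[
\sqrt{\beta}\leq\sqrt{\lambda(N_{n+1})}\leq\frac{\sqrt{\beta}+C\sqrt{\eps}}{1-\sqrt{2\eps}}.
\]
By \eqref{union}, the subgroup $N=\bigcup_nN_n$ satisfies $\lambda(N)=\beta$.

Now let $Y$ be hyperbolic of dimension $n\in\{2,3\}$. Then $\pi_1(Y)\in\mcc$ and $\lambda_0(\tilde{Y})=(n-1)^2/4$. If $\delta$ is the critical exponent of $N$, the Elstrodt--Patterson--Sullivan formula \cite{Sul} states that $\lambda(N)=\delta(n-1-\delta)$ when $\delta\geq(n-1)/2$, and $\lambda(N)=(n-1)^2/4$ otherwise. Since $\lambda(N)$ takes every value in $[0,(n-1)^2/4)$, the exponent $\delta$ takes every value in $(\frac{n-1}{2},\,n-1]$.
\end{proof}

\section{Concluding Remarks and Open Problems}\label{end}

\subsection{Other Groups}

Some hypothesis on $G$ is necessary in Theorem \ref{t2}. If $G$ is infinite and has Kazhdan's property (T), then the spectral radii of its infinite quotients are bounded away from $1$, while every finite quotient has spectral radius $1$. The set of values therefore has a gap just below $1$. This does not exclude an interval at the other end.

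\begin{question}\label{q1}
Let $G$ be a non-elementary hyperbolic group. Do the spectral radii of the quotients of $G$ fill some interval $[\rho(G,\mu),\,\rho(G,\mu)+\eps]$ with $\eps>0$?
\end{question}

The groups produced by Theorem \ref{t2} are direct limits, and for all but countably many values of $r$ they cannot be finitely presented. The remark in Section \ref{comp} shows that finitely presented groups give a dense set of values, but does not identify it.

\begin{question}\label{q2}
Which numbers are spectral radii of Cayley graphs of finitely presented groups?
\end{question}

\subsection{Other Invariants}

Kassabov and Pak \cite{KP} also obtain continuum many values for the asymptotic entropy and for the critical probability of percolation. Our comparison lemmas concern operator norms, and they give no control of either quantity along a chain.

\begin{question}\label{q3}
For fixed $d\geq3$, do the asymptotic entropies of the simple random walks on $d$-regular Cayley graphs fill an interval? Does the set of their critical probabilities contain an interval?
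\end{question}

\end{document}
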